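\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{proofclaim}{\medskip\noindent{\it Proof of the claim.}}{\hfill$\blacksquare$\medskip}
\def\eps{\varepsilon}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Ex}{\mathbb E}
\newcommand{\one}{\mathbf 1}

\title{The random Ramsey theorem for graphs of linear size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The random Ramsey theorem of R\"odl and Ruci\'nski shows that, for a fixed graph $H$ containing a cycle, $n^{-1/m_2(H)}$ is the threshold for every $r$-edge-colouring of $G_{n,p}$ to contain a monochromatic copy of $H$. Freschi, Martin and Treglown recently showed that the same density forces a monochromatic $H$-tiling of linear size. We prove that, up to a polylogarithmic factor in $p$, the $1$-statement holds for \emph{every} graph $H$ of bounded maximum degree on up to $cn$ vertices, with no assumption on its structure.

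We deduce this from an almost-spanning blow-up lemma for random graphs, which holds at the same density. We also show that $G_{n,p}$ contains all almost-spanning graphs of maximum degree $\Delta$ simultaneously once $p\ge n^{-2/(\Delta+1)}\log^{13}n$; the exponent of $n$ is best-possible. Our main tool is a large-deviation counterpart of the Park--Pham theorem. It yields a hypergraph container theorem whose bounds do not depend on the sizes of the edges.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The random Ramsey theorem for large graphs}
A central question in probabilistic combinatorics is how sparse a random graph can be while retaining the Ramsey properties of a complete graph. Let $G_{n,p}$ denote the binomial random graph on $[n]$. We say that a graph is \emph{$(H,r)$-Ramsey} if each of its $r$-edge-colourings contains a monochromatic copy of $H$. The \emph{$2$-density} $m_2(H)$ is the maximum of $(e(F)-1)/(|F|-2)$ over all subgraphs $F\subseteq H$ with $|F|\ge3$ (and is $0$ if there are none). For fixed $H$, the question is answered by the following celebrated result.

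\begin{theorem}[The random Ramsey theorem~\cite{RR}]\label{thm:RR}
Let $r\ge2$ and let $H$ be a graph containing a cycle. There exist $c,C>0$ such that $G_{n,p}$ is asymptotically almost surely (a.a.s.)\ $(H,r)$-Ramsey if $p\ge Cn^{-1/m_2(H)}$, and a.a.s.\ is not if $p\le cn^{-1/m_2(H)}$.
\end{theorem}

Chv\'atal, R\"odl, Szemer\'edi and Trotter~\cite{CRST} proved that $K_n$ is Ramsey for all bounded-degree graphs on $cn$ vertices. It is therefore natural to ask whether the $2$-density still governs the random problem when $H$ has linear size. This is known for some highly structured graphs. For paths it follows from work of Letzter~\cite{Letzter}. Freschi, Martin and Treglown~\cite{FMT} treated the case when $H$ consists of disjoint copies of a fixed graph, obtaining a random version of the Burr--Erd\H os--Spencer theorem~\cite{BES}; see~\cite{ACFMPY,LTWY} for independent work.

For arbitrary graphs of maximum degree $\Delta$, Kohayakawa, R\"odl, Schacht and Szemer\'edi~\cite{KRSS} showed that $p\ge C(\log n/n)^{1/\Delta}$ suffices. Conlon, Nenadov and Truji\'c~\cite{CNT} reached the optimal density $n^{-2/5}$ for $\Delta=3$. Allen and B\"ottcher~\cite{AB} obtained $n^{-1/(\Delta-1)+\eps}$ for $\Delta\ge4$, and $n^{-1/D+\eps}$ for $D$-degenerate graphs of bounded degree. As far as we are aware, these are the best general bounds in the literature.

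Our first main result answers the question for all bounded-degree graphs, up to a polylogarithmic factor. Let $\mathcal D(\Delta,\mu)$ denote the class of graphs $H$ with $\Delta(H)\le\Delta$ and $m_2(H)\le\mu$. Throughout, $\mu$ may depend on $n$.

\begin{theorem}\label{thm:ramsey}
Given $r,\Delta\in\mathbb N$, there exists $c>0$ such that the following holds. If $\mu\ge1$ and $p\ge n^{-1/\mu}\log^{24}n$, then a.a.s.\ every $r$-edge-colouring of $G_{n,p}$ has a colour class that contains every $H\in\mathcal D(\Delta,\mu)$ with $|H|\le cn$.
\end{theorem}

By Theorem~\ref{thm:RR}, the exponent $1/\mu$ is best-possible whenever $r\ge2$ and $\mu$ is the $2$-density of a fixed graph of maximum degree at most $\Delta$ that contains a cycle. For $\Delta\ge2$, every graph of maximum degree $\Delta$ has $2$-density at most $m_2(K_{\Delta+1})=(\Delta+2)/2$. So the threshold for being Ramsey for all such graphs on $cn$ vertices is $n^{-2/(\Delta+2)}$, up to a polylogarithmic factor. Similarly, $p\ge n^{-1/3}\log^{24}n$ suffices for planar graphs of bounded degree.

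The monochromatic tilings in~\cite{FMT} are asymptotically as large as those that can be guaranteed in the dense setting. Our next result is a general statement of this kind. Call $H$ \emph{$(m,\alpha,r)$-unavoidable} if every $m$-vertex graph of minimum degree at least $\alpha m$ is $(H,r)$-Ramsey.

\begin{theorem}\label{thm:transfer}
Let $r,\Delta\in\mathbb N$ and $0<\gamma<1/2$. If $\mu\ge1$ and $p\ge n^{-1/\mu}\log^{24}n$, then a.a.s.\ the following holds for all $\alpha\in[0,1]$ and all integers $\gamma n\le m\le(1-\gamma)n$. Every spanning subgraph $G\subseteq G_{n,p}$ with $\delta(G)\ge(\alpha+\gamma)pn$ is $(H,r)$-Ramsey for every $(m,\alpha,r)$-unavoidable $H\in\mathcal D(\Delta,\mu)$.
\end{theorem}

The case $r=1$ is already of interest. For example, it gives an almost-spanning version of the bandwidth theorem~\cite{BST} at density $n^{-1/\mu}\log^{24}n$. The sparse bandwidth theorem of~\cite{ABET}, which also treats spanning graphs, assumes $p\ge C(\log n/n)^{1/\Delta}$.

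\subsection{A sparse blow-up lemma and universality}
Both theorems follow from an embedding result. A pair $(U,V)$ of disjoint vertex sets in a graph $G$ is \emph{$(\eps,d,p)$-dense} if $e_G(U',V')\ge dp|U'||V'|$ for all $U'\subseteq U$ and $V'\subseteq V$ with $|U'|\ge\eps|U|$ and $|V'|\ge\eps|V|$. Given a graph $R$, an \emph{$(R,s,\eps,d,p)$-system} in $G$ is a collection $(V_i)_{i\in V(R)}$ of disjoint sets of size $s$ such that $(V_i,V_j)$ is $(\eps,d,p)$-dense whenever $ij\in E(R)$. Given a homomorphism $f:H\to R$, an \emph{$f$-embedding} is an embedding $\phi$ of $H$ into $G$ with $\phi(x)\in V_{f(x)}$ for all $x\in V(H)$.

\begin{theorem}\label{thm:blowup}
Given $\Delta\in\mathbb N$ and $d,\gamma\in(0,1)$, there exists $\eps>0$ such that the following holds for every fixed $\xi\in(0,1)$. If $\mu\ge1$ and $p\ge n^{-1/\mu}\log^{24}n$, then a.a.s.\ $G_{n,p}$ has this property. For every $G\subseteq G_{n,p}$, every $(R,s,\eps,d,p)$-system in $G$ with $s\ge\xi n$, every $H\in\mathcal D(\Delta,\mu)$ and every homomorphism $f:H\to R$ with $|f^{-1}(i)|\le(1-\gamma)s$ for all $i$, there is an $f$-embedding of $H$ into $G$.
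\end{theorem}

For fixed $H$, this is the K{\L}R conjecture for random graphs, which holds without the logarithmic factor~\cite{BMS,CGSS,ST}. For large $H$, the blow-up lemma of Allen, B\"ottcher, H\`an, Kohayakawa and Person~\cite{ABHKP} applies when $p\ge C(\log n/n)^{1/\Delta}$.

Our method also applies to universality. Conlon, Ferber, Nenadov and \v Skori\'c~\cite{CFNS} showed that, for $\Delta\ge3$, the graph $G_{n,p}$ a.a.s.\ contains all almost-spanning graphs of maximum degree $\Delta$ when $p\gg n^{-1/(\Delta-1)}\log^5n$. Ferber, Kronenberg and Luh~\cite{FKL} conjectured that the threshold for a perfect $K_{\Delta+1}$-tiling suffices, even for spanning graphs. We obtain the conjectured exponent in the almost-spanning case; $K_{\Delta+1}$-tilings show that it is best-possible.

\begin{theorem}\label{thm:universal}
Let $\Delta\in\mathbb N$ and $\gamma\in(0,1)$. If $p\ge n^{-2/(\Delta+1)}\log^{13}n$, then a.a.s.\ $G_{n,p}$ contains every graph $H$ with $\Delta(H)\le\Delta$ and $|H|\le(1-\gamma)n$.
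\end{theorem}

\subsection{Lower tails and containers}
Let $\mathcal H$ be a \emph{hypergraph} on $V$, that is, a family of non-empty subsets of $V$. A subset of $V$ is \emph{independent} if it contains no edge of $\mathcal H$. A \emph{cover} of $\mathcal H$ is a family $\mathcal G$ of non-empty subsets of $V$ such that every edge of $\mathcal H$ contains a member of $\mathcal G$. Set
$$\tau_q(\mathcal H):=\min\Bigl\{\sum_{U\in\mathcal G}q^{|U|}:\ \mathcal G\text{ is a cover of }\mathcal H\Bigr\}.$$
We write $V_p$ for the random set that includes each element of $V$ independently with probability~$p$.

For $q\le1/2$, Harris' inequality shows that $V_q$ is independent with probability at least $e^{-2\tau_q(\mathcal H)}$. Conversely, the Park--Pham theorem~\cite{PP}, which builds on~\cite{ALWZ,FKNP}, shows that if $\tau_q(\mathcal H)\ge1$ and $p$ exceeds $q$ by a logarithmic factor, then $V_p$ is independent with probability at most $1/2$. We prove a converse that remains sharp when $\tau_q(\mathcal H)$ is large.

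\begin{theorem}\label{thm:tail}
Let $\mathcal H$ be a hypergraph on a set $V$ of sufficiently large size $N$. If $\tau_q(\mathcal H)\ge1$ and $q\log^{11}N\le p\le1$, then
$$\Pb[V_p\text{ is independent}]\le e^{-\tau_q(\mathcal H)}.$$
\end{theorem}

The container theorems of~\cite{BMS,ST} are designed for hypergraphs whose edges have bounded size $k$. Campos and Samotij~\cite{CS}, whose work is the closest to ours, proved a version with fingerprints of size $O(k^2qN)$. In our applications $k$ is linear in $n$, so no polynomial dependence on $k$ is affordable. Combining their approach with Theorem~\ref{thm:tail} removes this dependence, at the cost of a power of $\log N$.

\begin{theorem}\label{thm:containers}
Let $\mathcal H$ be a hypergraph on a set $V$ of sufficiently large size $N$. Let $q,\zeta\in(0,1)$ satisfy $q\log^{11}N\le1/2$ and $\zeta qN\ge1$. For every independent set $I$ there exist $S\subseteq I$ and a set $C(S)\supseteq I$, determined by $S$ (and $\mathcal H,q,\zeta$), such that
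$$|S|\le4\zeta^{-1}qN\log^{22}N\qquad\text{and}\qquad\tau_q\bigl(\mathcal H[C(S)]\bigr)\le\zeta qN.$$
\end{theorem}

{\noindent\bf Remark.}
We have not optimised the powers of the logarithm, and we do not know whether the logarithmic factor in Theorem~\ref{thm:ramsey} can be replaced by a constant. For tilings it can~\cite{FMT}, so our results do not supersede that theorem.

\smallskip
{\noindent\bf Notation.}
Logarithms and entropies are to base $e$. We write $|H|$ and $e(H)$ for the numbers of vertices and edges of a graph $H$. Given a hypergraph $\mathcal H$, we write $\mathcal H[C]$ for the family of edges contained in $C$. In Sections~\ref{sec:tools}--\ref{sec:tail}, $V$ denotes a set of sufficiently large size $N$, and $\lambda:=\log N$. Constants in hierarchies are chosen from right to left.

\smallskip
{\noindent\bf Organisation of the paper.}
Section~\ref{sec:tools} contains the tools we need. In Section~\ref{sec:most} we prove a version of Theorem~\ref{thm:tail} in which we only look for most of an edge. We deduce Theorems~\ref{thm:tail} and~\ref{thm:containers} in Section~\ref{sec:tail}. In Section~\ref{sec:dense} we bound $\tau_q$ for copies of a large graph in a dense host. Theorems~\ref{thm:ramsey}--\ref{thm:universal} are proved in Section~\ref{sec:final}.

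\section{Useful tools}\label{sec:tools}

\subsection{Covers and spread measures}
Since the members of a cover are non-empty,
\begin{equation}\label{eq:boost}
\tau_{aq}(\mathcal H)\ge a\,\tau_q(\mathcal H)\qquad\text{for all }a\ge1.
\end{equation}

\begin{lemma}\label{lem:dual}
Let $\mathcal F$ be a non-empty hypergraph on $V$ whose edges have size at most $t$. There exist $M\ge\tau_q(\mathcal F)/(2t\lambda)$ and a random edge $T$ of $\mathcal F$ such that $\Pb[U\subseteq T]\le q^{|U|}/M$ for every non-empty $U\subseteq V$.
\end{lemma}

\begin{proof}
Computing $\tau_q(\mathcal F)$ is a weighted set cover problem with $|\mathcal F|\le N^t$ points to be covered. Let $M$ be the value of its linear programming relaxation. Chv\'atal's analysis of the greedy algorithm~\cite{Chv} gives $\tau_q(\mathcal F)\le(1+\log|\mathcal F|)M\le2t\lambda M$. By duality there are weights $y_T\ge0$ on $\mathcal F$, with sum $M$, such that $\sum_{T\supseteq U}y_T\le q^{|U|}$ for all non-empty $U$. Choose $T$ with probability $y_T/M$.
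\end{proof}

The next lemma is a version for sets of the density-restoring partition of G\"o\"os, Pitassi and Watson~\cite{GPW}.

\begin{lemma}\label{lem:restore}
Let $\kappa\in(0,1)$ and let $T$ be a random subset of $V$ that always contains a fixed set $B$. The possible values of $T$ can be partitioned into classes $P_i$, with associated sets $U_i\subseteq V\setminus B$, so that:
\begin{itemize}
\item[(a)] every member of $P_i$ contains $U_i$, and $\Pb[U\subseteq T\mid T\in P_i]\le\kappa^{|U|}$ for all $U\subseteq V\setminus(B\cup U_i)$;
\item[(b)] the index $\iota$ of the class containing $T$ has entropy at most $1+\log(1/\kappa)\,\Ex|U_\iota|$.
\end{itemize}
If $\Pb[U\subseteq T]<\kappa^{|U|}$ for all non-empty $U\subseteq V\setminus B$, then there is a single class and $U_1=\emptyset$.
\end{lemma}

\begin{proof}
Let $\Omega_1$ be the support of $T$. While $\Omega_i\ne\emptyset$, choose an inclusion-maximal $U_i\subseteq V\setminus B$ with $\Pb[U_i\subseteq T\mid T\in\Omega_i]\ge\kappa^{|U_i|}$; the empty set satisfies this inequality. Let $P_i$ consist of the members of $\Omega_i$ containing $U_i$, and set $\Omega_{i+1}:=\Omega_i\setminus P_i$. Maximality gives (a), and the final assertion is immediate. Writing $\omega_i:=\Pb[T\in\Omega_i]$, we have $\Pb[\iota=i]=\omega_i-\omega_{i+1}\ge\kappa^{|U_i|}\omega_i$. Thus (b) follows from
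$$\sum_i(\omega_i-\omega_{i+1})\log(1/\omega_i)\le\int_0^1\log(1/u)\,du=1.\qedhere$$
\end{proof}

\subsection{Talagrand's inequality}
Given a non-empty family $\mathcal B$ of subsets of $V$ and a set $X\subseteq V$, define
$$d_{\mathcal B}(X):=\max_w\ \min_{W\in\mathcal B}\ \sum_{x\in X\triangle W}w(x),$$
where the maximum is over all $w:V\to\mathbb R^{\ge0}$ with $\|w\|_2\le1$. Talagrand's convex distance inequality~\cite{Tal} states that $\Ex\exp(d_{\mathcal B}(V_p)^2/4)\le1/\Pb[V_p\in\mathcal B]$. By Jensen's inequality,
\begin{equation}\label{eq:tal}
\Ex\,d_{\mathcal B}(V_p)^2\le4\log\bigl(1/\Pb[V_p\in\mathcal B]\bigr).
\end{equation}

\subsection{The sparse regularity lemma}
The \emph{$p$-density} of a pair $(U,U')$ of disjoint sets is $e(U,U')/(p|U||U'|)$. The pair is \emph{$(\eps,p)$-regular} if its $p$-density changes by at most $\eps$ on passing to subsets of relative size at least $\eps$. We use the following coloured form of the sparse regularity lemma~\cite{Koh}; see~\cite[Theorem~5.2]{Letzter}.

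\begin{lemma}\label{lem:srl}
Given $\eps>0$ and $r,\ell_0\in\mathbb N$, there exist $\eta>0$ and $\ell_1\in\mathbb N$ with the following property. Let $G$ be a large $r$-edge-coloured $n$-vertex graph in which every pair of disjoint sets of size at least $\eta n$ has $p$-density at most $2$. Then $V(G)$ has an equipartition into between $\ell_0$ and $\ell_1$ parts such that all but an $\eps$-proportion of the pairs of parts are $(\eps,p)$-regular in every colour.
\end{lemma}

We will apply it through a standard consequence.

\begin{lemma}\label{lem:reduced}
Let $r\in\mathbb N$, $0<\gamma<1/2$, $d:=\gamma/(20r)$ and $\eps>0$. There exists $\xi>0$ such that if $pn\to\infty$, then a.a.s.\ the following holds for all $\alpha\in[0,1]$. For every $r$-edge-coloured spanning subgraph $G\subseteq G_{n,p}$ with $\delta(G)\ge(\alpha+\gamma)pn$, there exist disjoint sets $V_1,\dots,V_\ell$ of a common size $s\ge\xi n$ and an $r$-edge-coloured graph $R$ on $[\ell]$ such that
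\begin{itemize}
\item $\ell s\ge(1-\gamma/4)n$ and $\delta(R)\ge(\alpha+\gamma/2)\ell$;
\item for each $ij\in E(R)$, the pair $(V_i,V_j)$ is $(\eps,d,p)$-dense in the colour of $ij$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $\xi,\eta\ll1/\ell_1\ll1/\ell_0\ll\eps_0\ll\eps,d$. By Chernoff's bound, a.a.s.\ all pairs of disjoint sets of size at least $\eta n$ have $p$-density at most $1+\eps_0$ in $G_{n,p}$, and every set $U$ of size at least $\eta n$ spans at most $p|U|^2$ edges. Apply Lemma~\ref{lem:srl} with $\eps_0$ to obtain $\ell'$ parts. Discard the at most $\sqrt{\eps_0}\ell'$ parts that lie in more than $\sqrt{\eps_0}\ell'$ irregular pairs. Join two remaining parts in $R$ if they form a regular pair whose $p$-density in some colour is at least $2d$, and give the edge one such colour. Summing the degrees in $G$ over a remaining part $V_i$ yields
$$\alpha+\gamma\le d_R(i)/\ell'+2rd+O(\sqrt{\eps_0}),$$
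so $d_R(i)\ge(\alpha+\gamma/2)\ell'$. Finally, delete at most one vertex from each part to make the sizes equal.
\end{proof}

\section{Finding most of an edge}\label{sec:most}

The following lemma is the heart of the paper.

\begin{lemma}\label{lem:most}
Let $t\in\mathbb N$ and let $\mathcal F$ be a hypergraph on $V$ with $t/2<|T|\le t$ for all $T\in\mathcal F$. Suppose that $p:=\lambda^4q<1$ and $\tau:=\tau_q(\mathcal F)\ge\lambda^3$. Set
$$\mathcal B:=\{W\subseteq V:\ |T\setminus W|>|T|/\lambda\text{ for all }T\in\mathcal F\}.$$
Then $\Pb[V_p\in\mathcal B]\le e^{-\tau}$.
\end{lemma}

We first outline the argument. As in~\cite{MNSZ}, we plant a random edge $T$ in $X=V_p$ and resample it from its conditional distribution, obtaining an edge $T'$ that lies mostly in $X$. To apply~\eqref{eq:tal}, we need the vertices of $T'$ to be evenly distributed over $X$. This can fail, since $T'$ may be drawn to a small part of $X$ that happens to contain many edges. We therefore reveal a small portion of $T$ before resampling. We reveal it in pieces, and a telescoping sum shows that the conditional distribution of a typical next piece is controlled by its prior distribution. As this piece is small, a second moment calculation then suffices.

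\begin{proof}[Proof of Lemma~\ref{lem:most}]
Let $T$ and $M$ be given by Lemma~\ref{lem:dual}. Then
\begin{equation}\label{eq:M}
Mt\ge\tau/(2\lambda)\ge\lambda^2/2.
\end{equation}
Set $\kappa:=eq$, $\eps:=\kappa/p=e\lambda^{-4}$ and $K:=\lceil t\lambda^{-5/2}\rceil$.

\smallskip
\noindent{\bf Step 1: revealing $T$.}
Given $T$, let $x_1,\dots,x_K$ be independent uniformly random elements of $T$. We define \emph{histories} $h_0,\dots,h_K$ and sets $B_0\subseteq\dots\subseteq B_K\subseteq T$, where $B_k=B(h_k)$ is determined by $h_k$.

Apply Lemma~\ref{lem:restore} to $T$ with $B=\emptyset$. Let $h_0$ be the index of the class containing $T$, and let $B_0$ be the associated set. Having defined $h_k$, apply Lemma~\ref{lem:restore} to the conditional distribution of $T$ given $(h_k,x_{k+1})$, with $B=B_k\cup\{x_{k+1}\}$. If $T$ lies in the class $P_i$, set
$$h_{k+1}:=(h_k,x_{k+1},i),\qquad B_{k+1}:=B_k\cup\{x_{k+1}\}\cup U_i,\qquad J_k:=B_{k+1}\setminus B_k.$$
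By Lemma~\ref{lem:restore}(a),
\begin{equation}\label{eq:spread}
\Pb[U\subseteq T\mid h_k]\le\kappa^{|U|}\qquad\text{for all }U\subseteq V\setminus B_k.
\end{equation}

\begin{claim}\label{cl:size}
For $0\le k\le K$ we have $\Ex|B_k|\le k(\lambda+1)+2t/\lambda^2$.
\end{claim}

\begin{proofclaim}
Suppose first that $M\ge1$. Then $h_0$ is constant and $B_0=\emptyset$. Each $x_i$ has entropy at most $\lambda$. So by the chain rule and Lemma~\ref{lem:restore}(b), the entropy of $h_k$ is at most $k(\lambda+1)+\log(1/\kappa)\,\Ex|B_k|$. On the other hand, each value $h$ of $h_k$ has probability at most $\Pb[B(h)\subseteq T]\le q^{|B(h)|}$, so the entropy is at least $\log(1/q)\,\Ex|B_k|$. As $\kappa=eq$, we obtain $\Ex|B_k|\le k(\lambda+1)$.

If $M<1$, then the upper bound increases by $1$ and the lower bound decreases by $\log(1/M)$. The claim follows since $1+\log(1/M)\le1/M\le2t/\lambda^2$ by~\eqref{eq:M}.
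\end{proofclaim}

\noindent{\bf Step 2: likelihood ratios.}
Let $X$ be a copy of $V_p$, independent of everything so far, and set $Z:=X\cup T$. For a fixed set $J\subseteq V\setminus B_k$, inequality~\eqref{eq:spread} gives
\begin{equation}\label{eq:inZ}
\Pb[J\subseteq Z\mid h_k]=p^{|J|}\,\Ex\bigl[p^{-|J\cap T|}\mid h_k\bigr]\le p^{|J|}\sum_{U\subseteq J}(\kappa/p)^{|U|}=\bigl(p(1+\eps)\bigr)^{|J|}.
\end{equation}
For a value $h$ of $h_k$ and a set $z\subseteq V$, define
$$\Lambda(h,z):=\Ex\bigl[p^{-|T\setminus B(h)|}\one_{T\subseteq z}\mid h_k=h\bigr].$$
Note that $\Lambda(h,z)=0$ unless $B(h)\subseteq z$. Since $\Pb[Z=z\mid T]=\one_{T\subseteq z}\,p^{-|T|}\,\Pb[X=z]$, we have
\begin{equation}\label{eq:joint}
\Pb[h_k=h,\,Z=z]=\Pb[h_k=h]\;p^{-|B(h)|}\,\Lambda(h,z)\,\Pb[X=z].
\end{equation}
Let $h'$ be a value of $h_{k+1}$ that extends $h$, and write $\Pb[h'\mid h]:=\Pb[h_{k+1}=h'\mid h_k=h]$. Set $J(h'):=B(h')\setminus B(h)$ and, when $\Lambda(h,z)>0$, set
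$$\rho(h',z):=(1+\eps)^{|J(h')|}\,\frac{\Lambda(h',z)}{\Lambda(h,z)}.$$
By~\eqref{eq:joint},
\begin{equation}\label{eq:post}
\Pb[h_{k+1}=h'\mid h_k=h,\,Z=z]=\Pb[h'\mid h]\,\bigl(p(1+\eps)\bigr)^{-|J(h')|}\,\rho(h',z)\,\one_{J(h')\subseteq z}.
\end{equation}
Write $\rho_k:=\rho(h_{k+1},Z)$, which is always positive.

\begin{claim}\label{cl:ratio}
We have $\sum_{k=0}^{K-1}\Pb[\rho_k\ge e^2]\le2\eps t$.
\end{claim}

\begin{proofclaim}
By~\eqref{eq:post} and~\eqref{eq:inZ}, we have $\Ex[1/\rho_k]\le1$. The function $\log u+1/u-1$ is non-negative for $u>0$, and is at least $1$ for $u\ge e^2$. Hence $\Pb[\rho_k\ge e^2]\le\Ex\log\rho_k$. The sum of these expectations telescopes, giving
$$\sum_{k=0}^{K-1}\Ex\log\rho_k\le\eps t+\Ex\log\Lambda(h_K,Z)-\Ex\log\Lambda(h_0,Z).$$
Applying~\eqref{eq:inZ} with $J=T^*\setminus B_K$, for each possible value $T^*$ of $T$ given $h_K$, shows that $\Ex\Lambda(h_K,Z)\le(1+\eps)^t$. By~\eqref{eq:joint},
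$$\Ex[1/\Lambda(h_0,Z)]\le\sum_h\Pb[h_0=h]\,p^{-|B(h)|}\,\Pb[B(h)\subseteq X]=1.$$
So by Jensen's inequality, $\Ex\log\Lambda(h_K,Z)\le\eps t$ and $\Ex\log\Lambda(h_0,Z)\ge0$.
\end{proofclaim}

\noindent{\bf Step 3: weights on $X$.}
From now on, let $k$ be uniformly random in $\{0,\dots,K-1\}$, independent of everything else. Call a set \emph{small} if its size is at most $\lambda^{5/2}$. Define $\pi(x,J):=\Pb[x_{k+1}=x,\,J_k=J]$ and
$$w_X(x):=\sum_{J\ni x,\ J\text{ small}}\pi(x,J)\,p^{-|J|}\,\one_{J\subseteq X}.$$
Note that $w_X$ vanishes outside $X$.

\begin{claim}\label{cl:l2}
We have $\Ex\|w_X\|_2^2\le4q/(pMt)$.
\end{claim}

\begin{proofclaim}
Whenever $x\in U$, we have
$$\sum_{J^*\supseteq U}\pi(x,J^*)\le\Pb[x_{k+1}=x,\,U\subseteq T]\le\frac{2q^{|U|}}{Mt}.$$
Summing over $x$ and over small sets $J,J^*$ containing $x$, we therefore obtain
$$\Ex\|w_X\|_2^2=\sum_{x,J,J^*}\pi(x,J)\pi(x,J^*)\,p^{-|J\cap J^*|}\le\frac2{Mt}\sum_{x,J}\pi(x,J)\sum_{U:\,x\in U\subseteq J}(q/p)^{|U|}.$$
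The innermost sum equals $(q/p)(1+q/p)^{|J|-1}\le2q/p$, as $J$ is small. Moreover, $\sum_{x,J}\pi(x,J)\le1$.
\end{proofclaim}

For each value of $X$, choose $W(X)\in\mathcal B$ to minimise $\sum_{x\in X\setminus W(X)}w_X(x)$; this is possible since $\emptyset\in\mathcal B$.

\begin{claim}\label{cl:l1}
We have $\Ex\sum_{x\in X\setminus W(X)}w_X(x)\ge1/(2e^2\lambda)$.
\end{claim}

\begin{proofclaim}
Draw $(T',h')$ from the conditional distribution of $(T,h_{k+1})$ given $(k,h_k,Z)$, independently of all other variables given $(k,h_k,Z)$. Thus $(k,h_k,Z,T',h')$ has the same distribution as $(k,h_k,Z,T,h_{k+1})$. Let $x'$ be the vertex that plays the role of $x_{k+1}$ in $h'$, and set $J':=J(h')$. Given $(k,h_k,X,T,T')$, the vertex $x'$ is uniformly distributed in $T'$. Since $T'\in\mathcal F$ and $W(X)\in\mathcal B$, it follows that
\begin{equation}\label{eq:miss}
\Pb[x'\notin W(X)]>1/\lambda.
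\end{equation}
If $x'\notin W(X)$, then one of the following events occurs:
\begin{itemize}
\item[(i)] $x'\in B_k$;
\item[(ii)] $J'$ is not small;
\item[(iii)] $\rho(h',Z)\ge e^2$;
\item[(iv)] $J'$ is small, $\rho(h',Z)<e^2$ and $J'\not\subseteq X$;
\item[(v)] $J'$ is small, $\rho(h',Z)<e^2$, $J'\subseteq X$ and $x'\in J'\setminus W(X)$.
\end{itemize}
We show that each of (i)--(iv) has probability $O(\lambda^{-3/2})$. As $k\le K-1\le t\lambda^{-5/2}$, Claim~\ref{cl:size} shows that (i) has probability at most $2\Ex|B_k|/t=O(\lambda^{-3/2})$. The same claim gives $\Ex|J'|\le\Ex|B_K|/K=O(\lambda)$, so Markov's inequality handles (ii). By Claim~\ref{cl:ratio}, (iii) has probability at most $2\eps t/K=O(\lambda^{-3/2})$.

For the last two events, condition on $(k,h_k,X,T)$. By~\eqref{eq:post}, each value $g$ of $h'$ with $\rho(g,Z)<e^2$ has conditional probability at most
\begin{equation}\label{eq:dom}
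e^2\,\Pb[g\mid h_k]\,p^{-|J(g)|}\,\one_{J(g)\subseteq Z}.
\end{equation}
By~\eqref{eq:inZ}, every fixed $J\subseteq V\setminus B_k$ satisfies
$$\Pb[J\subseteq Z,\ J\not\subseteq X\mid k,h_k]\le p^{|J|}\bigl((1+\eps)^{|J|}-1\bigr).$$
So (iv) has probability at most $e^2\bigl((1+\eps)^{\lambda^{5/2}}-1\bigr)=O(\lambda^{-3/2})$.

By~\eqref{eq:miss}, event (v) must therefore have probability at least $1/(2\lambda)$. In this event $J'\subseteq X$, so we may replace $Z$ by $X$ in~\eqref{eq:dom}, and the resulting bound does not involve $T$. As $(k,h_k)$ is independent of $X$, averaging over $(k,h_k)$ shows that (v) has probability at most $e^2\,\Ex\sum_{x\in X\setminus W(X)}w_X(x)$.
\end{proofclaim}

By the choice of $W(X)$, we have $\sum_{x\in X\setminus W(X)}w_X(x)\le\|w_X\|_2\,d_{\mathcal B}(X)$. Hence Claims~\ref{cl:l2} and~\ref{cl:l1}, the Cauchy--Schwarz inequality and~\eqref{eq:tal} give
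$$\frac1{4e^4\lambda^2}\le\frac{4q}{pMt}\cdot4\log\bigl(1/\Pb[V_p\in\mathcal B]\bigr).$$
Using~\eqref{eq:M} and $p=\lambda^4q$, we conclude that $\log(1/\Pb[V_p\in\mathcal B])\ge\lambda\tau/(128e^4)\ge\tau$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:tail} and~\ref{thm:containers}}\label{sec:tail}

\subsection{Proof of Theorem~\ref{thm:tail}}
We use the minimal fragments of Park and Pham~\cite{PP}, with one change. Each random set is split into two parts. The first part defines the fragments, and the second is used to test whether the large fragments have a cheap cover. The point is that the counting argument involves only the randomness of the split, and so it survives conditioning on an event of tiny probability.

Write $\tau:=\tau_q(\mathcal H)$ and $q_1:=\lambda^5q$. Set $L:=\lceil\log_2N\rceil+1\le2\lambda$ and $t_j:=2^{L-j}$ for $j\in[L]$. Let $\sigma:=10^{-8}$ and $p_1:=\lambda^9q/\sigma$, so that $Lp_1\le p$. Let $Y_1,\dots,Y_L$ be independent copies of $V_{p_1}$, and let $\mathcal A$ be the event that their union is an independent set of $\mathcal H$. It suffices to prove that $\Pb[\mathcal A]\le e^{-\tau}$.

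Form $X_j$ by keeping each element of $Y_j$ independently with probability $\sigma$, and set $W_j:=Y_j\setminus X_j$. Let $\mathcal H_0:=\mathcal H$. For $j\in[L]$, consider the inclusion-minimal members of $\{A\setminus W_j:A\in\mathcal H_{j-1}\}$. Let $\mathcal F_j$ consist of those of size greater than $t_j/2$, and let $\mathcal H_j$ consist of the others. By induction, all members of $\mathcal H_{j-1}$, and hence of $\mathcal F_j$, have size at most $t_j$. Let $\mathcal E_j$ be the event that some $T\in\mathcal F_j$ satisfies $|T\setminus X_j|\le|T|/\lambda$.

\begin{claim}\label{cl:split}
For each $j\in[L]$ we have $\Pb[\mathcal E_j\mid Y_1,\dots,Y_L,X_1,\dots,X_{j-1}]\le4^{-t_j}$.
\end{claim}

\begin{proofclaim}
The conditioning fixes $Y:=Y_j$ and $\mathcal H_{j-1}$, and $X_j$ is then a $\sigma$-random subset of $Y$. Write $t:=t_j$. We bound the sum of $\Pb[X_j=X]$ over all pairs $(X,T)$ such that $T$ witnesses $\mathcal E_j$ when $X_j=X$.

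Map such a pair to $(X\setminus T,\,T\setminus X)$. The image determines the set
$$(Y\setminus X)\cup T=\bigl(Y\setminus(X\setminus T)\bigr)\cup(T\setminus X),$$
which contains a member of $\mathcal H_{j-1}$. Let $A$ be the first such member in some fixed ordering. Then $A\setminus(Y\setminus X)\subseteq T$, and equality holds by the minimality of $T$. In particular, $T\cap X\subseteq A$. Since the image and $T\cap X$ together determine $(X,T)$, each image has at most $2^t$ preimages.

There are at most $(N+1)^{t/\lambda}\le e^{2t}$ possibilities for $T\setminus X$. As $|T\cap X|\ge t/4$, we also have
$$\Pb[X_j=X]=\Bigl(\frac\sigma{1-\sigma}\Bigr)^{|T\cap X|}\Pb[X_j=X\setminus T]\le(2\sigma)^{t/4}\,\Pb[X_j=X\setminus T].$$
Summing over the possible images gives a total of at most $(2e^2)^t(2\sigma)^{t/4}\le4^{-t}$.
\end{proofclaim}

The event $\mathcal A$ is determined by $Y_1,\dots,Y_L$, and $\sum_j4^{-t_j}\le1/3$. So by Claim~\ref{cl:split}, with probability at least $\frac23\Pb[\mathcal A]$ the event $\mathcal A$ occurs and no $\mathcal E_j$ does.

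Suppose that $\mathcal A$ occurs. The union of any member of $\mathcal H_j$ with $W_1\cup\dots\cup W_j$ contains an edge of $\mathcal H$, so no $\mathcal H_j$ contains the empty set. In particular, $\mathcal H_L=\emptyset$. Every member of $\mathcal H_{j-1}$ contains a member of $\mathcal F_j\cup\mathcal H_j$. Thus, by~\eqref{eq:boost},
$$\lambda^5\tau\le\tau_{q_1}(\mathcal H)\le\sum_{j=1}^L\tau_{q_1}(\mathcal F_j),$$
and so $\tau_{q_1}(\mathcal F_j)\ge\lambda^4\tau/2\ge\lambda^3$ for some $j$.

Now fix $j$ and condition on $W_1,\dots,W_j$. This determines $\mathcal F_j$, whose members are subsets of $V\setminus W_j$. Each element of $V\setminus W_j$ lies in $X_j$ independently with probability at least $\sigma p_1=\lambda^4q_1$. Hence if $\tau_{q_1}(\mathcal F_j)\ge\lambda^4\tau/2$, then Lemma~\ref{lem:most} shows that $\mathcal E_j$ fails with conditional probability at most $\exp(-\lambda^4\tau/2)$. Altogether,
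$$\Pb[\mathcal A]\le\tfrac32L\exp(-\lambda^4\tau/2)\le e^{-\tau},$$
as required.\qed

\subsection{Proof of Theorem~\ref{thm:containers}}
The construction of $S$ and $C(S)$ below follows the hard-core container lemma of Campos and Samotij~\cite{CS}; we include the short argument for completeness.

Set $p:=q\lambda^{11}\le1/2$ and $\delta:=\zeta/(2\lambda^{11})$. For $S\subseteq V$, let $g(S)$ be the probability that $S\cup V_p$ is independent. Choose an inclusion-maximal $S\subseteq I$ with $g(S)\le(1-\delta)^{|S|}$; the empty set satisfies this inequality. Since $g(S)\ge(1-p)^N\ge e^{-2pN}$, we have $|S|\le2pN/\delta=4\zeta^{-1}qN\lambda^{22}$. Define
$$C=C(S):=\{v\in V:\ g(S\cup\{v\})\ge(1-\delta)g(S)\}.$$
The maximality of $S$ ensures that $I\subseteq C$.

Let $Y$ be distributed as $V_p$ conditioned on $S\cup V_p$ being independent. Each $v\in C$ satisfies $\Pb[v\in Y]=p\,g(S\cup\{v\})/g(S)\ge(1-\delta)p$. Order $C$, and let $p_v$ be the conditional probability that $v\in Y$ given which earlier vertices of $C$ lie in $Y$. Subsets of independent sets are independent, so $p_v\le p$.

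By convexity, for $0\le u\le p$ the Kullback--Leibler divergence of $\mathrm{Bernoulli}(u)$ from $\mathrm{Bernoulli}(p)$ is at most $(1-u/p)\log\frac1{1-p}\le2(p-u)$. So by the chain rule, the divergence of $Y\cap C$ from $C_p$ is at most $2\delta pN=\zeta qN$. As $Y\cap C$ is always independent, it follows that
$$\Pb[C_p\text{ is independent}]\ge e^{-\zeta qN}.$$
Theorem~\ref{thm:tail}, applied to $\mathcal H[C]$ viewed as a hypergraph on $V$, now gives $\tau_q(\mathcal H[C])\le\zeta qN$.\qed

\section{Embeddings that avoid a cover}\label{sec:dense}

To apply Theorems~\ref{thm:tail} and~\ref{thm:containers}, we need to know that the copies of $H$ in a dense graph have no cheap cover. We prove this using the counting method of Rosenfeld~\cite{Ros}.

\begin{lemma}\label{lem:dense}
Given $\Delta\in\mathbb N$ and $d,\gamma\in(0,1)$, there exist $\eps,c\in(0,1)$ such that the following holds. Let $G$ be a graph with an $(R,s,\eps,d,1)$-system. Let $H$ be a graph with at least one edge and $\Delta(H)\le\Delta$, and let $f:H\to R$ be a homomorphism with $|f^{-1}(i)|\le(1-\gamma)s$ for all $i$. Suppose that $q\in(0,1)$ and $\Phi\ge|H|$ satisfy
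\begin{equation}\label{eq:Phi}
(cs)^{|F|}q^{e(F)}\ge\Phi\qquad\text{for every connected }F\subseteq H\text{ with }e(F)\ge1.
\end{equation}
Then the hypergraph $\mathcal H:=\{\phi(E(H)):\phi\text{ is an $f$-embedding of $H$ into }G\}$ satisfies $\tau_q(\mathcal H)>\Phi$.
\end{lemma}

\begin{proof}
Set $\beta:=\gamma d^\Delta s/4$ and $c:=\gamma d^\Delta/(8\Delta)$, so that $cs=\beta/(2\Delta)$. Choose $\eps\le\gamma d^\Delta$ small enough that $\Delta\eps(s/\beta)^\Delta\le1/2$.

Let $\mathcal G$ be any family of non-empty sets of edges with $\sum_{Q\in\mathcal G}q^{e(Q)}\le\Phi$, where we regard each $Q\in\mathcal G$ as a graph without isolated vertices. For $U\subseteq V(H)$, call an $f$-embedding of $H[U]$ \emph{valid} if its image contains no member of $\mathcal G$. Let $a(U)$ be the number of valid embeddings of $H[U]$; so $a(\emptyset)=1$. We prove by induction on $|U|$ that
\begin{equation}\label{eq:count}
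a(U)\ge\beta\,a(U\setminus\{x\})\qquad\text{for all }x\in U.
\end{equation}
This gives $a(V(H))>0$, so $\mathcal G$ is not a cover of $\mathcal H$, and the lemma follows.

Fix $x\in U$ and set $U':=U\setminus\{x\}$. By the inductive hypothesis,
\begin{equation}\label{eq:remove}
a(U'\setminus Y)\le\beta^{-|Y|}a(U')\qquad\text{for all }Y\subseteq U'.
\end{equation}

We first show that most valid embeddings of $H[U']$ have many extensions. Let $Y:=N_H(x)\cap U'$, and fix a valid embedding of $H[U'\setminus Y]$. It leaves a set $A\subseteq V_{f(x)}$ of at least $\gamma s$ vertices unused. For each $y\in Y$ and each $A'\subseteq A$ with $|A'|\ge\eps s$, fewer than $\eps s$ vertices of $V_{f(y)}$ have fewer than $d|A'|$ neighbours in $A'$. Applying this to the vertices of $Y$ in turn, we see that all but at most $\Delta\eps s^{|Y|}$ tuples in $\prod_{y\in Y}V_{f(y)}$ have at least $d^\Delta|A|\ge4\beta$ common neighbours in $A$.

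By~\eqref{eq:remove}, the number of valid embeddings of $H[U']$ that send $Y$ to an exceptional tuple is therefore at most $\Delta\eps(s/\beta)^{|Y|}a(U')\le a(U')/2$. Every other valid embedding of $H[U']$ extends to an $f$-embedding of $H[U]$ in at least $4\beta$ ways. So there are at least $2\beta a(U')$ extensions in total.

Next we bound the number of these extensions $\phi$ that are not valid. The image of such a $\phi$ contains some $Q\in\mathcal G$, and necessarily $\phi(x)\in V(Q)$. Then $\phi^{-1}$ restricts to an embedding $\psi$ of $Q$ into $H[U]$ whose image contains $x$. Moreover, $\phi$ is determined by $Q$, $\psi$ and a valid embedding of $H[U\setminus\psi(V(Q))]$. Let $b(Q)$ be the number of embeddings of $Q$ into $H$ whose image contains $x$. By~\eqref{eq:remove}, the number of extensions that are not valid is at most
$$\beta\,a(U')\sum_{Q\in\mathcal G}b(Q)\beta^{-|Q|}.$$
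Suppose that $b(Q)>0$ and that $Q$ has components $F_1,\dots,F_j$. Each $F_i$ is isomorphic to a connected subgraph of $H$ with at least one edge. Choosing the preimage of $x$ and a starting point for each other component gives $b(Q)\le|Q|\,|H|^{j-1}\Delta^{|Q|}$. So by~\eqref{eq:Phi} and $\Phi\ge|H|$,
$$b(Q)\beta^{-|Q|}\le\frac1{|H|}\prod_{i=1}^j|H|\Bigl(\frac{2\Delta}\beta\Bigr)^{|F_i|}\le\frac1{|H|}\prod_{i=1}^j\frac{|H|\,q^{e(F_i)}}\Phi\le\frac{q^{e(Q)}}\Phi.$$
Thus at most $\beta a(U')$ extensions are not valid, which proves~\eqref{eq:count}.
\end{proof}

\section{Proofs of Theorems~\ref{thm:ramsey}--\ref{thm:universal}}\label{sec:final}

In this section the ground set is $V:=E(K_n)$, so $N=\binom n2$ and $V_p=G_{n,p}$. We may ignore graphs $H$ without edges.

\subsection{Proof of Theorem~\ref{thm:blowup}}
Let $\eps$ and $c$ be given by Lemma~\ref{lem:dense} on input $\Delta$, $d/2$ and $\gamma$. Set
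$$\zeta:=(c\xi)^2,\qquad q:=\zeta^{-1}n^{-1/\mu},\qquad\Phi:=\zeta qn^2=n^{2-1/\mu}\ge n.$$
Since $p\le1$, we have $q\log^{11}N\le1/2$ for large $n$. Also $1\le\zeta qN\le\Phi$.

Let $H\in\mathcal D(\Delta,\mu)$ and $s\ge\xi n$. Every connected $F\subseteq H$ with an edge satisfies $e(F)-1\le\mu(|F|-2)$. Moreover, $csq^\mu\ge c\xi\zeta^{-\mu}\ge1$. Hence
$$(cs)^{|F|}q^{e(F)}\ge(cs)^2q\,(csq^\mu)^{|F|-2}\ge\Phi,$$
so~\eqref{eq:Phi} holds.

There are $\exp(O(n\log n))$ choices for the labelled graph $H$, the map $f$ and the sets $V_i$. For each choice, let $\mathcal H$ be the hypergraph on $V$ consisting of the edge sets of $f$-embeddings of $H$ into $K_n$, and apply Theorem~\ref{thm:containers} to $\mathcal H$. Each fingerprint $S$ has size $O(\Phi\log^{22}n)$. So altogether we obtain $\exp(O(\Phi\log^{23}n))$ containers, each of which is a graph on $[n]$.

Consider a container $C$ and disjoint sets $U,U'\subseteq[n]$ of size at least $\eps\xi n$ with $e_C(U,U')<\frac d2|U||U'|$. By Chernoff's bound, the probability that $C\cap G_{n,p}$ has at least $dp|U||U'|$ edges between $U$ and $U'$ is at most
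$$\exp\bigl(-dp|U||U'|/6\bigr)\le\exp\bigl(-\Omega(\Phi\log^{24}n)\bigr).$$
By a union bound, a.a.s.\ this happens for no choice of $C$, $U$ and $U'$. Assume from now on that this is the case.

Let $G$, $(V_i)$, $H$ and $f$ be as in the theorem, and suppose for a contradiction that there is no $f$-embedding of $H$ into $G$. Then $E(G)$ is independent in the corresponding hypergraph $\mathcal H$. So $G\subseteq C\cap G_{n,p}$ for some container $C$ with $\tau_q(\mathcal H[C])\le\Phi$. By our assumption, every pair $(V_i,V_j)$ that is $(\eps,d,p)$-dense in $G$ is $(\eps,d/2,1)$-dense in $C$. Thus $(V_i)$ is an $(R,s,\eps,d/2,1)$-system in $C$, and Lemma~\ref{lem:dense} gives $\tau_q(\mathcal H[C])>\Phi$, a contradiction.\qed

\subsection{Proofs of Theorems~\ref{thm:ramsey} and~\ref{thm:transfer}}
Given $r$, $\Delta$ and $0<\gamma<1/2$, set $d:=\gamma/(20r)$. Let $\eps$ be given by Theorem~\ref{thm:blowup} on input $\Delta$, $d$ and $\gamma/2$, and let $\xi$ be given by Lemma~\ref{lem:reduced}. Then a.a.s.\ $G_{n,p}$ satisfies the conclusions of both results; assume that it does.

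\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Let $G$ be $r$-edge-coloured, and let $R$, $\ell$ and $s$ be given by Lemma~\ref{lem:reduced}. Form an $r$-edge-coloured blow-up of $R$ on $m$ vertices, in which each vertex is replaced by an independent set of size $\lfloor m/\ell\rfloor$ or $\lceil m/\ell\rceil$. Since $m\ge\gamma n$ and $\ell\le1/\xi$, for large $n$ this graph has minimum degree at least $\alpha m$. It therefore contains a monochromatic copy of $H$.

This copy gives a homomorphism $f$ from $H$ to a colour class of $R$. As $m\le(1-\gamma)n$ and $\ell s\ge(1-\gamma/4)n$, we have $|f^{-1}(i)|\le\lceil m/\ell\rceil\le(1-\gamma/2)s$ for all $i$. By Theorem~\ref{thm:blowup}, the same colour class of $G$ contains $H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ramsey}]
Let $k$ be the $r$-colour Ramsey number of $K_{\Delta+1}$, and take $\gamma:=1/(4k)$. As $pn/\log n\to\infty$, a.a.s.\ $\delta(G_{n,p})\ge(1-\gamma)pn$. Given an $r$-edge-colouring of $G_{n,p}$, apply Lemma~\ref{lem:reduced} with $\alpha:=1-2\gamma$. Then $\delta(R)\ge(1-1/(2k))\ell$, so $R$ contains a copy of $K_k$, and hence a monochromatic copy of $K_{\Delta+1}$.

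Every $H\in\mathcal D(\Delta,\mu)$ with $|H|\le\xi n/2$ has a homomorphism to this clique, and each fibre has size at most $s/2$. By Theorem~\ref{thm:blowup}, the corresponding colour class of $G_{n,p}$ contains all such $H$. So we may take $c:=\xi/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:universal}}
Let $c$ be given by Lemma~\ref{lem:dense} on input $\Delta$, $1/2$ and $\gamma/2$. Set $s:=\lfloor n/(\Delta+1)\rfloor$ and $\mu:=(\Delta+1)/2$. Fix $\Delta+1$ disjoint $s$-sets in $K_n$; they form a system with $R=K_{\Delta+1}$.

Let $H$ be as in the theorem. By the Hajnal--Szemer\'edi theorem~\cite{HS}, $H$ has a proper $(\Delta+1)$-colouring $f$ whose classes differ in size by at most one. For large $n$, each class has size at most $(1-\gamma/2)s$.

Every connected $F\subseteq H$ satisfies $e(F)\le\mu(|F|-1)$. So if $q_0:=An^{-1/\mu}$ for a sufficiently large constant $A$, then
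$$(cs)^{|F|}q_0^{e(F)}\ge cs\,(csq_0^\mu)^{|F|-1}\ge n$$
whenever $F$ has an edge. By Lemma~\ref{lem:dense}, the hypergraph $\mathcal H$ of $f$-embeddings of $H$ satisfies $\tau_{q_0}(\mathcal H)>n$.

Set $q:=2\Delta q_0\log n$. Then $\tau_q(\mathcal H)\ge2\Delta n\log n$ by~\eqref{eq:boost}, and $p\ge q\log^{11}N$ for large $n$. Hence Theorem~\ref{thm:tail} gives
$$\Pb[H\not\subseteq G_{n,p}]\le n^{-2\Delta n}.$$
There are at most $n^{\Delta n+1}$ choices for $H$, so a union bound completes the proof.\qed

\begin{thebibliography}{99}

\bibitem{AB} P. Allen and J. B\"ottcher, Partition universality for graphs of bounded degeneracy and degree, arXiv:2211.15819.

\bibitem{ABET} P. Allen, J. B\"ottcher, J. Ehrenm\"uller and A. Taraz, The bandwidth theorem in sparse graphs, \emph{Adv. Comb.} (2020).

\bibitem{ABHKP} P. Allen, J. B\"ottcher, H. H\`an, Y. Kohayakawa and Y. Person, Blow-up lemmas for sparse graphs, arXiv:1612.00622.

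\bibitem{ALWZ} R. Alweiss, S. Lovett, K. Wu and J. Zhang, Improved bounds for the sunflower lemma, \emph{Ann. of Math.} 194 (2021).

\bibitem{ACFMPY} L. Arag\~ao, X. Cheng, R. Filipe, R. Miyazaki, D. Peng and Z. Yan, Ramsey properties for tilings in random graphs, arXiv:2605.21471.

\bibitem{BMS} J. Balogh, R. Morris and W. Samotij, Independent sets in hypergraphs, \emph{J. Amer. Math. Soc.} 28 (2015).

\bibitem{BST} J. B\"ottcher, M. Schacht and A. Taraz, Proof of the bandwidth conjecture of Bollob\'as and Koml\'os, \emph{Math. Ann.} 343 (2009).

\bibitem{BES} S. A. Burr, P. Erd\H os and J. H. Spencer, Ramsey theorems for multiple copies of graphs, \emph{Trans. Amer. Math. Soc.} 209 (1975).

\bibitem{CS} M. Campos and W. Samotij, Towards an optimal hypergraph container lemma, arXiv:2406.06617.

\bibitem{Chv} V. Chv\'atal, A greedy heuristic for the set-covering problem, \emph{Math. Oper. Res.} 4 (1979).

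\bibitem{CRST} V. Chv\'atal, V. R\"odl, E. Szemer\'edi and W. T. Trotter, The Ramsey number of a graph with bounded maximum degree, \emph{J. Combin. Theory Ser. B} 34 (1983).

\bibitem{CFNS} D. Conlon, A. Ferber, R. Nenadov and N. \v Skori\'c, Almost-spanning universality in random graphs, \emph{Random Structures Algorithms} 50 (2017).

\bibitem{CGSS} D. Conlon, W. T. Gowers, W. Samotij and M. Schacht, On the K{\L}R conjecture in random graphs, \emph{Israel J. Math.} 203 (2014).

\bibitem{CNT} D. Conlon, R. Nenadov and M. Truji\'c, The size-Ramsey number of cubic graphs, \emph{Bull. Lond. Math. Soc.} 54 (2022).

\bibitem{FKL} A. Ferber, G. Kronenberg and K. Luh, Optimal threshold for a random graph to be 2-universal, \emph{Trans. Amer. Math. Soc.} 372 (2019).

\bibitem{FKNP} K. Frankston, J. Kahn, B. Narayanan and J. Park, Thresholds versus fractional expectation-thresholds, \emph{Ann. of Math.} 194 (2021).

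\bibitem{FMT} A. Freschi, R. R. Martin and A. Treglown, Ramsey numbers of multiple copies of a graph and the random Ramsey theorem, arXiv:2605.22395.

\bibitem{GPW} M. G\"o\"os, T. Pitassi and T. Watson, Query-to-communication lifting for BPP, \emph{SIAM J. Comput.} 49 (2020).

\bibitem{HS} A. Hajnal and E. Szemer\'edi, Proof of a conjecture of P. Erd\H os, in \emph{Combinatorial Theory and its Applications II}, North-Holland, 1970.

\bibitem{Koh} Y. Kohayakawa, Szemer\'edi's regularity lemma for sparse graphs, in \emph{Foundations of Computational Mathematics}, Springer, 1997.

\bibitem{KRSS} Y. Kohayakawa, V. R\"odl, M. Schacht and E. Szemer\'edi, Sparse partition universal graphs for graphs of bounded degree, \emph{Adv. Math.} 226 (2011).

\bibitem{Letzter} S. Letzter, Path Ramsey number for random graphs, \emph{Combin. Probab. Comput.} 25 (2016).

\bibitem{LTWY} H. Liu, M. Turevskii, L. Wang and Z. Yan, Structural reductions for monochromatic matchings and Ramsey tilings, arXiv:2606.24863.

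\bibitem{MNSZ} E. Mossel, J. Niles-Weed, N. Sun and I. Zadik, A second moment proof of the spread lemma, arXiv:2209.11347.

\bibitem{PP} J. Park and H. T. Pham, A proof of the Kahn--Kalai conjecture, \emph{J. Amer. Math. Soc.} 37 (2024).

\bibitem{RR} V. R\"odl and A. Ruci\'nski, Threshold functions for Ramsey properties, \emph{J. Amer. Math. Soc.} 8 (1995).

\bibitem{Ros} M. Rosenfeld, Another approach to non-repetitive colorings of graphs of bounded degree, \emph{Electron. J. Combin.} 27 (2020).

\bibitem{ST} D. Saxton and A. Thomason, Hypergraph containers, \emph{Invent. Math.} 201 (2015).

\bibitem{Tal} M. Talagrand, Concentration of measure and isoperimetric inequalities in product spaces, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 81 (1995).

\end{thebibliography}

\end{document}
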